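\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1)}~}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title{Failure of regularity for three-dimensional traveling gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

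\begin{abstract}
We prove that three-dimensional traveling gravity water waves need not be smooth. In any depth, finite or infinite, and for every sufficiently large $s$, we construct doubly periodic irrotational waves, arbitrarily close to a uniform flow, whose free surface is of class $C^s$ and is no more regular near any point. These waves carry a streamline which is nowhere $C^\infty$. We also construct $C^\infty$ waves whose surface is nowhere analytic and belongs to no Gevrey class. Thus Lewy's theorem and the analyticity of streamlines, which hold in two dimensions even with vorticity, both fail in three dimensions in the absence of surface tension.
\end{abstract}

\maketitle

\section{Introduction}

A steady water wave without stagnation points is usually much smoother than the equations require. This is well understood in two dimensions. Lewy \cite{Lewy} proved that the profile of an irrotational wave is real analytic. Constantin and Escher \cite{CE} obtained the analyticity of the streamlines beneath the surface of a rotational wave. Chen, Li and Wang \cite{CLW} showed that all streamlines, the free surface included, are analytic when the vorticity is only H\"older continuous, and Escher and Matioc \cite{EM} extended this to integrable vorticity functions. The present paper concerns the same question in three dimensions.

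With surface tension the three-dimensional irrotational problem is elliptic, and Craig and Matei \cite{CM} proved that a sufficiently regular free surface is analytic. For pure gravity waves ellipticity is lost, and small divisors appear already in the existence theory. Doubly periodic waves on deep water were constructed by Iooss and Plotnikov \cite{IP,IP2}; see \cite{FMT} for recent work on quasi-periodic waves. The a priori regularity of symmetric doubly periodic waves was taken up by Alazard and M\'etivier \cite{AM}. They proved that an $H^{12}$ wave is $C^\infty$ provided that three numbers attached to it satisfy a Diophantine condition. They also recall from \cite{KN} that there is no regularity when gravity is absent, since a uniform stream may then run under any cylindrical surface parallel to it. Gravity destroys that example. To our knowledge, it has remained unknown whether every sufficiently regular three-dimensional gravity wave without stagnation points is smooth, or even analytic.

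We show that the answer to both questions is negative. For every large $s$ there are waves of class exactly $C^s$, and there are $C^\infty$ waves whose derivatives grow faster than any prescribed sequence; see Theorems \ref{th1} and \ref{th2}. The waves are irrotational, unforced, doubly periodic and arbitrarily small, and the bed is flat. So the loss of regularity is not inherited from any of the data. In particular the Diophantine hypothesis of \cite{AM} cannot be removed.

The waves are limits of infinitely many successive bifurcations. The linearization at a smooth wave has approximate eigenvalues $m-\nu n^2+\kappa$, where $n$ and $m$ are the longitudinal and transverse wave numbers, and $\nu,\kappa$ depend on the wave. We move $(\nu,\kappa)$ slightly so that one very high mode becomes almost resonant while all the others stay away from resonance. We then bifurcate along this mode with amplitude $n^{-2s}$. The main difficulty is that each bifurcation imposes one equation, whereas the problem has only two parameters. To continue indefinitely, one must show that the new wave is again nondegenerate \emph{with $\nu$ and $\kappa$ held fixed}. This reduces to the nonvanishing of a cubic coefficient, which we compute in the limit of high frequency. In that limit the longitudinal variable acts as time, and the new mode becomes a plane standing wave.

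Several ingredients come from earlier work. The coordinates adapted to the surface streamlines, and the numbers $\nu,\kappa$, are due in essence to \cite{IP,AM}, following the work \cite{IPT} on standing waves; we give a direct version of this reduction. Prescribing $(\nu,\kappa)$ and solving for the physical parameters is the counterterm method of Moser \cite{Moser}. The frequency correction for standing waves that emerges in Section \ref{sec5} is classical \cite{PP}. The overall scheme is in the spirit of the Liouville constructions of Anosov and Katok \cite{AK}.

The paper is arranged as follows. Section \ref{sec2} contains the equations, the main results and a reformulation. In Section \ref{sec3} we derive the main results from a proposition describing a single bifurcation. Section \ref{sec4} treats the linearized operator, and Section \ref{sec5} the cubic coefficient. The proposition is proved in Section \ref{sec6}.

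\section{Preliminaries and main results}\label{sec2}

\subsection{The governing equations}

Consider an irrotational gravity wave on water of depth $d\in(0,\infty]$, in the frame moving with the wave. We choose units in which the wave speed is $1$ and the period in the direction of propagation is $2\pi$. Let $\mu>0$ be the gravitational constant in these units and $2\pi/\tau$ the transverse period, and put $p=(\mu,\tau)$. We write the horizontal position as $(x,y/\tau)$ with $(x,y)\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Accordingly $\nabla=(\p_x,\tau\p_y)$, the operators $\dv$ and $\Delta$ are formed with $\nabla$, and $\nabla_3=(\nabla,\p_z)$. The surface $z=\eta(x,y)$ and the velocity potential $\Phi$ satisfy
\begin{subequations}\label{ww}
\begin{align}
\Delta\Phi+\Phi_{zz}&=0, && -d<z<\eta,\label{ww1}\\
\Phi_z-\nabla\eta\cdot\nabla\Phi&=0, && z=\eta,\label{ww2}\\
\tfrac12|\nabla_3\Phi|^2+\mu\eta&=\tfrac12, && z=\eta,\label{ww3}\\
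\Phi_z&=0, && z=-d,\label{ww4}
\end{align}
\end{subequations}
with $\Phi-x$ periodic. If $d=\infty$, then \eqref{ww4} is replaced by $\nabla_3\Phi\to(1,0,0)$ as $z\to-\infty$. A solution is \emph{symmetric} if $\eta$ is even in $x$ and in $y$, while $\Phi$ is odd in $x$ and even in $y$. For such a solution the curve $x\mapsto(x,0,\eta(x,0))$ is a streamline.

\subsection{Statement of the main results}

For real $r\ge0$ we denote by $C^r$ the usual H\"older class.

\begin{theorem}\label{th1}
There is an absolute constant $s_0$ with the following property. Let $0<d\le\infty$, $p_*\in(0,\infty)^2$, $s\ge s_0$ and $\eps>0$ be given. Then for some $p$ the problem \eqref{ww} has a symmetric solution with
\begin{equation}\label{small}
|p-p_*|+\norm{\eta}_{C^s(\mathbb T^2)}+\sup|\nabla_3\Phi-(1,0,0)|<\eps
\end{equation}
such that
\begin{enumerate}[\rm(i)]
\item $\eta\notin C^r(\mathsf B)$ for every $r>s$ and every disc $\mathsf B\subset\mathbb T^2$;
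\item $\eta(\cdot,0)\notin C^r(\mathsf I)$ for every $r>2s$ and every interval $\mathsf I$.
\end{enumerate}
\end{theorem}

The next result shows that $C^\infty$ regularity does not improve either.

\begin{theorem}\label{th2}
Let $d,p_*,s,\eps$ be as above, and let $(M_r)_{r\in\mathbb N}$ be any sequence of positive numbers. Then for some $p$ the problem \eqref{ww} has a symmetric $C^\infty$ solution satisfying \eqref{small} such that, for every disc $\mathsf B$ and every interval $\mathsf I$,
\[
\sup_{r\in\mathbb N}M_r^{-1}\norm{\eta}_{C^r(\mathsf B)}=\sup_{r\in\mathbb N}M_r^{-1}\norm{\eta(\cdot,0)}_{C^r(\mathsf I)}=\infty.
\]
In particular, if $M_r=(r!)^r$, then neither the surface nor the streamline $y=0$ is analytic, or of any Gevrey class, near any point.
\end{theorem}

\begin{remark}
By \eqref{small} these waves have no stagnation points. We make no attempt to compute $s_0$. The waves are highly resonant, and the theorems say nothing about the analyticity of the Diophantine waves of \cite{IP}.
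\end{remark}

\subsection{Reformulation}\label{reform}

Write $\av u$ for the mean of $u$ over $\mathbb T^2$, and $\av{u,v}=\av{uv}$. Let $C_e^\infty$ consist of the smooth real functions that are even in both variables, and $C_o^\infty$ of those that are odd in the first variable and even in the second. In what follows $\eta\in C_e^\infty$ is small.

Let $G=G(\eta)$ be the Dirichlet--Neumann operator. Thus $Gw=(\varphi_z-\nabla\eta\cdot\nabla\varphi)|_{z=\eta}$, where $\varphi$ is the harmonic extension of $w$ with $\varphi_z=0$ at the bed. This operator is symmetric, with principal symbol
\[
\lambda(\xi)=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}.
\]
We write $\lambda(\xi,\xi')$ for the bilinear form associated with $\lambda(\xi)^2$, and $G^{-1}$ for the inverse of $G$ on functions of mean zero, extended by zero on constants. The derivative of $G$ with respect to $\eta$ is (see \cite{Lannes})
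\begin{equation}\label{shape}
G'(\eta)[h]w=-G(hB_w)-\dv(hV_w),\qquad B_w=\frac{Gw+\nabla\eta\cdot\nabla w}{1+|\nabla\eta|^2},\quad V_w=\nabla w-B_w\nabla\eta .
\end{equation}

Given $\eta$, let $\Phi-x$ be the harmonic extension of $G^{-1}\eta_x$. Then \eqref{ww1}, \eqref{ww2} and \eqref{ww4} hold. With $(V,B)=\nabla_3\Phi|_{z=\eta}$, the problem becomes the single equation
\[
F(\eta,p):=\tfrac12(|V|^2+B^2-1)+\mu\eta=0 .
\]
By \eqref{shape}, $F$ is the $L^2$ gradient of
\begin{equation}\label{energy}
E(\eta)=\tfrac12\mu\av{\eta^2}-\tfrac12\av{\eta_x,G(\eta)^{-1}\eta_x}.
\end{equation}
Put $\D=V\cdot\nabla$ and $a=\mu+\D B>0$. At any $\eta$, whether or not it is a solution, the linearization is
\begin{equation}\label{lin}
F_\eta h=ah+\D w,\qquad w=G^{-1}\dv(Vh).
\end{equation}
Eliminating $h$ gives
\begin{equation}\label{defL}
Lw=\dv(a^{-1}VF_\eta h),\qquad Lw:=Gw+\dv(a^{-1}V\D w).
\end{equation}

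We now introduce coordinates adapted to $L$. The component $V^1>0$ of $V$ is even in both variables, and $V^2$ is odd in both. So the solutions of $dy/dx=\tau V^2/V^1$ are even in $x$, and hence $2\pi$-periodic. Label these streamlines by their value $y_0$ at $x=0$. Integrating along them, define
\[
X=\frac1{I(y_0)}\int_0^x\frac{\sqrt{a\lambda(\nabla y_0)}}{V^1}\,dx',\qquad
Y=\frac1\nu\int_0^{y_0}I^{-2},
\]
where the function $I$ and the number $\nu$ are chosen so that $X-x$ and $Y-y$ are periodic. Then $(X,Y)$ is a diffeomorphism of $\mathbb T^2$ commuting with both reflections, and
\begin{equation}\label{eik}
\D Y=0,\qquad (\D X)^2=\nu a\lambda(\nabla Y).
\end{equation}
Set
\[
J=\det\frac{\p(X,Y)}{\p(x,y)},\qquad \psi=\Big(\frac{J}{\lambda(\nabla Y)}\Big)^{1/2},\qquad q=\p_X\log\psi,\qquad UW=\psi\,W(X,Y).
\]
Let $U^*$ be the adjoint of $U$ for the measures $dX\,dY$ and $dx\,dy$. By \eqref{eik},
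\[
\int a^{-1}(\D UW)^2dx\,dy=\nu\int(W_X+qW)^2dX\,dY.
\]
Therefore
\begin{equation}\label{bL}
\bL:=U^*LU=\bG+\nu\p_X^2-\nu(q^2-q_X),\qquad \bG=U^*GU.
\end{equation}
The principal symbol of $\bG$ at $k=(n,m)$ is $((m+\beta n)^2+\Theta n^2)^{1/2}$, and we denote its subprincipal symbol at $(0,1)$ by $\lambda_0$. Here
\begin{equation}\label{coef}
\beta=\frac{\lambda(\nabla X,\nabla Y)}{\lambda(\nabla Y)^2},\qquad
\Theta=\frac{\tau^2(1+|\nabla\eta|^2)J^2}{\lambda(\nabla Y)^4},\qquad
\lambda_0=\frac{\nabla^2\eta(V,V)}{2\lambda(\nabla Y)(|V|^2+B^2)} .
\end{equation}
The last formula follows from a standard fact. The subprincipal symbol of the normal Dirichlet--Neumann operator at a covector is $-\frac12$ times the normal curvature in the direction annihilated by that covector, convex domains having positive curvature; see \cite[Section 3]{IP} or \cite[Chapter 12, Appendix C]{Taylor}. Finally define
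\begin{equation}\label{kappa}
\kappa=\Big\langle\Big(\frac{\beta^2}{4\nu}+\frac{\Theta}{2\nu}+\lambda_0-\nu q^2\Big)J\Big\rangle,\qquad \omega(\eta,p)=(\nu,\kappa).
\end{equation}
At $\eta=0$ we have $(X,Y)=(x,y)$ and
\begin{equation}\label{flat}
\nu=\frac1{\mu\tau},\qquad\kappa=\frac{\mu}{2\tau}.
\end{equation}

\subsection{Notations and tame estimates}

From now on $d$ and $p_*$ are fixed, and $\norm\cdot_r$ is the norm of $H^r(\mathbb T^2)$. All the maps above are built from $G^{\pm1}$, products, compositions, inverses of diffeomorphisms, flows and integrations. They are therefore smooth tame maps of $(\eta,p)$; see \cite[Part II]{Ham} and \cite{Lannes}. We use this in the following form. There are an absolute integer $r_0\ge3$ and a number $\eps_0>0$ such that, for $\norm\eta_{r_0}<\eps_0$ and $p$ near $p_*$, each such map $T$ satisfies
\begin{equation}\label{tame}
\norm{T^{(j)}[h_1,\dots,h_j]}_r\le C_r\Big(\sum_i\norm{h_i}_{r+r_0}\prod_{l\ne i}\norm{h_l}_{r_0}+(1+\norm\eta_{r+r_0})\prod_l\norm{h_l}_{r_0}\Big)
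\end{equation}
for $0\le j\le4$ and $r\geq0$. We shall increase $r_0$ and decrease $\eps_0$ finitely many times, and we put $r_1=3r_0$.

The map $p\mapsto\omega(0,p)$ in \eqref{flat} is a diffeomorphism of $(0,\infty)^2$. So for $\norm\eta_{r_0}<\eps_0$ and $|\omega-\omega(0,p_*)|<\eps_0$ we can solve $\omega(\eta,p)=\omega$ for $p=p(\eta,\omega)$. We always work in this range, and study
\[
\F(\eta,\omega)=F(\eta,p(\eta,\omega)),\qquad A=\F_\eta=F_\eta+F_p\,p_\eta .
\]
The map $\F$ also satisfies \eqref{tame}. The operator $A$ differs from the symmetric operator $F_\eta$ by a term of rank at most two.

\section{Construction of the irregular waves}\label{sec3}

For $k=(n,m)$ with integers $n\ge1$ and $m\ge0$, put $\Lambda(k)=m-\nu n^2+\kappa$. Let $\mathrm{DC}(\gamma)$ be the set of $\omega=(\nu,\kappa)$ such that
\begin{equation}\label{DC}
|\Lambda(k)|\ge\gamma n^{-3/2}
\end{equation}
for all such $k$. We call $\omega$ \emph{Diophantine} if, for some $\gamma>0$, it belongs to $\mathrm{DC}(\gamma)$ and is a density point of that set. Since $\sum n^{-3/2}<\infty$, almost every $\omega$ is Diophantine.

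\begin{definition}
A pair $(\eta,\omega)$ with $\eta\in C_e^\infty$ is an \emph{admissible wave} if $\F(\eta,\omega)=0$, the point $\omega$ is Diophantine, and $A$ is injective on $C_e^\infty$.
\end{definition}

The flat state $(0,\omega)$ is admissible for almost every $\omega$. Indeed $F_p=0$ there, so $A$ is a Fourier multiplier. Its symbol is $\mu$ at $\xi=0$ and $\mu-n^2/(|\xi|\tanh(d|\xi|))$ at $\xi=(n,\tau m)\ne0$, and for almost every $p$ it has no zero.

\begin{proposition}\label{key}
There is an absolute constant $s_0>r_1$ with the following property. Let $(\eta_0,\omega_0)$ be an admissible wave and let $s\ge s_0$. Then there is a sequence of admissible waves $(\eta,\omega)$ along which $\omega\to\omega_0$ and
\begin{align*}
\norm{\eta-\eta_0}_{C^r}&\to0&&\text{for every }r<s,\\
\norm{\eta}_{C^r(\mathsf B)}&\to\infty&&\text{for every $r>s$ and every disc }\mathsf B,\\
\norm{\eta(\cdot,0)}_{C^r(\mathsf I)}&\to\infty&&\text{for every $r>2s$ and every interval }\mathsf I.
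\end{align*}
\end{proposition}

This is proved in Section \ref{sec6}. We first deduce the main results.

\begin{proof}[Proof of Theorem \ref{th1}]
Enumerate the discs and intervals with rational centers and radii as $\mathsf B_i$ and $\mathsf I_i$. Start from an admissible flat state $(0,\omega^0)$ with $\omega^0$ close to $\omega(0,p_*)$. At the $j$th step apply Proposition \ref{key} with the exponent $s+1/j$. For any $\eps_j>0$ it gives an admissible wave $(\eta^j,\omega^j)$ with
\[
\norm{\eta^j-\eta^{j-1}}_{C^s}+|\omega^j-\omega^{j-1}|<\eps_j
\]
and
\begin{equation}\label{large}
\norm{\eta^j}_{C^{s+2/j}(\mathsf B_i)}>j,\qquad \norm{\eta^j(\cdot,0)}_{C^{2s+3/j}(\mathsf I_i)}>j\qquad(i\le j).
\end{equation}
H\"older norms are lower semicontinuous under uniform convergence, so \eqref{large} is stable under small uniform perturbations of $\eta^j$. We may thus choose the $\eps_j$ successively so that $\sum\eps_j$ is as small as we like and the limit $\eta\in C^s$ satisfies all the inequalities \eqref{large}. These imply (i) and (ii). By continuity $F(\eta,p)=0$ for $p=\lim p(\eta^j,\omega^j)$. The bound on the velocity in \eqref{small} follows from the Schauder estimates.
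\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Argue in the same way, using the exponent $s+j$ at the $j$th step. Require $\eta^j-\eta^{j-1}$ to be small in $C^{s+j-1}$. In place of \eqref{large}, fix an integer $r>2(s+j)$ and require the $C^r$ norms on $\mathsf B_i$ and $\mathsf I_i$, $i\le j$, to exceed $jM_r$. The sequence then converges in $C^\infty$, and its limit has the stated properties.
\end{proof}

\section{The linearized operator}\label{sec4}

The aim of this section is an estimate for $A$ that is insensitive to one resonant mode.

\begin{proposition}\label{linear}
{\rm(a)} If $\eta\in C_e^\infty$ and $\omega\in\mathrm{DC}(\gamma)$ for some $\gamma>0$, then $A$ is Fredholm of index zero on $C_e^\infty$.

{\rm(b)} Let $(\eta_0,\omega_0)$ be admissible, with $\omega_0\in\mathrm{DC}(\gamma)$. Suppose that $\eta\in C_e^\infty$, that $\norm{\eta-\eta_0}_{r_1}+|\omega-\omega_0|$ is small enough, and that $\omega$ satisfies \eqref{DC} with $\gamma/2$ for all $k$ except possibly one, $k_*$. Then there is a linear functional $\pi$ on $C_e^\infty$ such that
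\begin{equation}\label{hyper}
\norm h_r\le C_r\big(\norm{Ah}_{r+r_1}+\norm\eta_{r+r_1}\norm{Ah}_{r_1}\big)\qquad\text{for }h\in\ker\pi,\ r\ge0 .
\end{equation}
The smallness required and the constants $C_r$ are independent of $k_*$, and the $C_r$ are independent of $\eta$ and $\omega$.
\end{proposition}

We need two lemmas, whose proofs are given at the end of the section. Write $e_k=e^{i(nX+mY)}$.

\begin{lemma}\label{symbol}
For every $M\geq1$ and $k\in\mathbb Z^2\setminus\{0\}$,
\[
e_{-k}\bG(e_kb)=\sum_{j<M}\bG_j(k)b+R_M(k)b .
\]
Here $\bG_j(k)$ is a differential operator of order at most $j$, whose coefficients are tame in $\eta$, smooth in $k$ and homogeneous of degree $1-j$ in $k$. For some $r'=r'(M)$, and for $\norm\eta_{r'}$ bounded,
\[
\norm{R_M(k)b}_r\le C_r|k|^{1-M}\big(\norm b_{r+r'}+\norm\eta_{r+r'}\norm b_{r'}\big).
\]
\end{lemma}

\begin{lemma}\label{WKB}
Let $k=(n,m)$ with $n\geq1$, and put $\rho=m-\nu n^2$.

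{\rm(a)} There are functions $b_0,b_1,b_2$, tame in $(\eta,p)$, independent of $k$ and equal to $1,0,0$ at $\eta=0$, such that $b=b_0+n^{-1}b_1+n^{-2}b_2$ satisfies
\[
\norm{e_{-k}\bL(e_kb)-\Lambda(k)b}_r\le C_r(1+\norm\eta_{r+r_0})(1+|\rho|)n^{-2}\qquad\text{if }|\rho|\le\nu n^2/2 .
\]

{\rm(b)} Let $\rho$ be bounded and let $\eta$ range over a bounded subset of $C^\infty$. For every $M$ there are finite sums
\[
b=b_0+\sum_{j\geq1}n^{-j}b_j,\qquad\delta=\Lambda(k)+\sum_{j\ge2}n^{-j}\delta_j\in\mathbb R,
\]
with coefficients depending smoothly on $(\eta,p,\rho)$, such that $e_{-k}\bL(e_kb)=\delta b+O(n^{-M})$ in $C^\infty$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{linear}]
\step1 We conjugate $\bL$ to a diagonal operator, up to a remainder. Let $\Pi$ be the projection onto real functions odd in $X$ and even in $Y$. It commutes with $\bL$, and $\Pi(-ie_k)=\sin nX\cos mY$. For a family of functions $c_k$ and for $W=\sum W_k\sin nX\cos mY$, put
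\[
\Op(c)W=\sum_kW_k\,\Pi(-ie_kc_k).
\]
Expand each $c_k$ in a Fourier series, and use $(1+|k+l|)^r\le2(1+|k|)^r+C_r(1+|l|)^r$ and $\sum_l(1+|l|)^{-3}<\infty$. This gives, for $\sigma\geq0$ and with an absolute constant $C$,
\begin{equation}\label{op}
\norm{\Op(c)W}_r\le C\sup_k|k|^\sigma\norm{c_k}_3\,\norm W_{r-\sigma}+C_r\sup_k\norm{c_k}_{r+3}\norm W_0 .
\end{equation}
No regularity in $k$ is needed here.

Let $s_k$ be the function $b$ of Lemma \ref{WKB}(a) if $|\Lambda(k)|\le|k|^{3/4}$ and $|k|$ exceeds a large fixed constant. Otherwise let $s_k=1$. Put $t_k=e_{-k}\bL(e_ks_k)-\Lambda(k)s_k$. We claim that
\begin{equation}\label{tk}
\norm{t_k}_r\le C_r(1+\norm\eta_{r+r_0})\big(|k|^{-1}+|k|^{-1/4}|\Lambda(k)|\big).
\end{equation}
In the first case $n^2$ is comparable to $|k|$, and \eqref{tk} follows from Lemma \ref{WKB}(a). In the second case Lemma \ref{symbol} gives $t_k=O(n)$. This suffices for bounded $k$, and if $|\Lambda(k)|>|k|^{3/4}$ then
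\[
n\le C(|\Lambda(k)|^{1/2}+|k|^{1/2})\le C|k|^{-1/4}|\Lambda(k)|.
\]

Put $S=\Op(s)$. By \eqref{op}, for small $\eps_0$ we have $\norm{(S-1)W}_0\le\frac12\norm W_0$ and
\[
\norm{(S-1)W}_r\le\tfrac12\norm W_r+C_r(1+\norm\eta_{r+r_0})\norm W_0.
\]
So the Neumann series for $S^{-1}$ converges in every $H^r$, with a tame bound.

If \eqref{DC} holds at $k$, then $|\Lambda(k)|\ge c_\gamma|k|^{-3/4}$. By \eqref{tk} we then have $t_k/\Lambda(k)=O(|k|^{-1/4})$. Let $\mathcal K=\Op(t/\Lambda)$, where the symbol is set to zero at $k_*$ if there is an exceptional mode, and let $\Lambda$ also denote the diagonal operator with entries $\Lambda(k)$. By \eqref{op}, $\mathcal K$ gains a quarter of a derivative. Moreover
\begin{equation}\label{conj}
\bL W=(S+\mathcal K)v,\qquad v=\Lambda S^{-1}W,
\end{equation}
for all $W$ such that the coefficient $(S^{-1}W)_{k_*}$ vanishes.

\step2 We prove (a). There is no exceptional mode, and $S$ and $\Lambda$ are automorphisms of $C_o^\infty$. The operator $S+\mathcal K$ is Fredholm of index zero on $L^2$, and $v\in L^2$ is smooth whenever $(S+\mathcal K)v$ is. Hence $L$ is Fredholm of index zero on $C_o^\infty$. The operator
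\[
(h,w)\mapsto\big(ah+\D w,\ Gw-\dv(Vh)\big)
\]
reduces to $L$ on eliminating $h$, and to $F_\eta$ on eliminating $w$. So $F_\eta$, and with it $A$, is Fredholm of index zero.

We also note that any $h\in H^{r_0}$ with $Ah=0$ is smooth. Indeed $F_\eta h$ is then smooth. By \eqref{defL} and \eqref{conj} so is $w$, and hence so is $h=a^{-1}(F_\eta h-\D w)$.

\step3 We prove (b). Let $w$ be as in \eqref{lin}, let $W=U^{-1}w$, and put $\pi(h)=(S^{-1}W)_{k_*}$. If $\pi(h)=0$, then \eqref{op}, \eqref{conj} and interpolation give
\[
\norm v_r\le C_r\big(\norm{\bL W}_r+(1+\norm\eta_{r+r_0})\norm v_0\big).
\]
Moreover $\norm v_0\le C\norm W_2\le C\norm h_2$. Since $\Lambda^{-1}$ loses at most one derivative, \eqref{lin}, \eqref{defL} and \eqref{tame} yield
\begin{equation}\label{high}
\norm h_r\le C_r\big(\norm{Ah}_{r+3}+(1+\norm\eta_{r+r_0})\norm h_{r_0}\big).
\end{equation}
It remains to show that $\norm h_{r_0}\le C\norm{Ah}_{r_1}$. If this failed, there would be $(\eta_j,\omega_j)\to(\eta_0,\omega_0)$ in $H^{r_1}\times\mathbb R^2$ and $h_j\in\ker\pi_j$ with $\norm{h_j}_{r_0}=1$ and $\norm{A_jh_j}_{r_1}\to0$. By \eqref{high} the $h_j$ are bounded in $H^{2r_0}$. A subsequence therefore converges in $H^{r_0}$ to a nonzero element of the kernel of $A$ at $(\eta_0,\omega_0)$. This element is smooth by Step 2, which contradicts admissibility.
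\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{symbol}]
Extend $(X,Y)$ to coordinates $(X,Y,Z)$ in the fluid, in which the surface is $Z=0$ and which agree with $(x,y,z)$ for $Z\le-d_0$, where $d_0=\min(1,d/2)$. Laplace's equation takes divergence form, with a uniformly positive matrix $\mathsf A$ that is tame in $\eta$. The function $\bG W$ is $\psi$ times the conormal derivative of the solution with trace $\psi W$. Write this solution as $e_kv$. Then $\nabla_k\cdot\mathsf A\nabla_kv=0$, where $\nabla_k=(\p_X+in,\p_Y+im,\p_Z)$.

Expand $\mathsf A$ in powers of $Z$, and look for $v$ in the form $\sum_{j<M+2}|k|^{-j}v_j(X,Y,|k|Z)$. In its last variable each $v_j$ solves a second order ordinary differential equation with constant coefficients. Exactly one characteristic root has positive real part. So there is a unique decaying solution with $v_0=\psi b$ and $v_j=0$, $j\ge1$, at $Z=0$. It is a polynomial times an exponential, and it involves at most $j$ derivatives of $b$. The conormal derivatives of these terms give the $\bG_j(k)$.

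After multiplication by a cutoff supported in $Z>-d_0$, the sum solves the equation up to an error $O(|k|^{-M})$, with tame bounds on all tangential derivatives. Let $v'$ be the correction, which has zero trace. The energy estimate bounds $\norm{\nabla_kv'}_{L^2}$ by the error, uniformly in $k$. Now $\p_X$ and $\p_Y$ commute with $\nabla_k$. Differentiating the equation and using the Moser product inequalities, we thus obtain tame bounds $O(|k|^{-M})$ for all tangential derivatives of $\nabla_kv'$. The equation gives one $Z$ derivative of the conormal component of $\mathsf A\nabla_kv'$ at the cost of a factor $|k|$. The trace inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{WKB}]
The operator $\bG_0(k)$ is multiplication by the principal symbol, and
\[
\bG_1(0,1)=-i(\p_Y+\beta\p_X)-\tfrac i2\beta_X+\lambda_0.
\]
Expand $\bG_j(k)=m^{1-j}\bG_j(n/m,1)$ in powers of $n/m$ and substitute $m=\nu n^2+\rho$. By \eqref{bL},
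\[
e_{-k}\bL e_k\sim\rho+n\mathcal A+\sum_{j\ge0}n^{-j}\mathcal B_j,
\]
where the $\mathcal B_j$ are differential operators and
\[
\mathcal A=2i\nu\p_X+\beta,\qquad
\mathcal B_0=\nu\p_X^2-i\p_Y-i\beta\p_X-\tfrac i2\beta_X+\frac\Theta{2\nu}+\lambda_0-\nu(q^2-q_X).
\]
The $\mathcal B_j$ are polynomials in $\rho$, and $\mathcal B_1$ does not depend on $\rho$. Stopping after $\mathcal B_1$ leaves an error $O((1+|\rho|)n^{-2})$ for $|\rho|\le\nu n^2/2$. The reflection $X\mapsto-X$ commutes with $\bL$ and changes the sign of $n$. Hence $\mathcal A$ and the $\mathcal B_j$ with $j$ odd reverse parity in $X$, while those with $j$ even preserve it.

We solve $\mathcal Ab_0=0$ and
\begin{equation}\label{hier}
\mathcal Ab_{j+1}+(\mathcal B_0-\kappa)b_j+\sum_{l=1}^j(\mathcal B_l-\delta_l)b_{j-l}=0\qquad(j\ge0),
\end{equation}
with $b_j$ of parity $(-1)^j$ in $X$, and with $\delta_l=0$ for odd $l$. The function $\theta=(2\nu)^{-1}\int_0^X\beta$ is periodic and even in $X$, and $\mathcal A=2i\nu e^{i\theta}\p_Xe^{-i\theta}$. So $\mathcal Au=f$ is solvable exactly when $e^{-i\theta}f$ has zero mean in $X$, and $u$ is determined up to a term $c(Y)e^{i\theta}$. For odd $j$ the solvability condition for \eqref{hier} holds by parity.

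For even $j$ we use the free term $c_j(Y)e^{i\theta}$ in $b_j$. A direct computation gives
\[
\frac1{2\pi}\int e^{-i\theta}(\mathcal B_0-\kappa)(ce^{i\theta})\,dX=-ic'+(P-\kappa)c,
\]
where
\[
P(Y)=\frac1{2\pi}\int\Big(\theta_Y+\frac{\beta^2}{4\nu}+\frac\Theta{2\nu}+\lambda_0-\nu q^2\Big)dX .
\]
By \eqref{kappa} the mean of $P$ is $\kappa$. So the condition for $j=0$ is met by the periodic function $c_0=\exp\big(i\int_0^Y(\kappa-P)\big)$. For even $j\geq2$ the condition reads $-ic_j'+(P-\kappa)c_j=\delta_jc_0+(\text{known terms})$. This has a periodic solution for exactly one value of $\delta_j$.

Solving \eqref{hier} for $j=0,1$, with $c_2=0$, proves (a). Continuing further proves (b). Since $\bL$ is symmetric, $\operatorname{Im}\delta=O(n^{-M})$, so we may replace $\delta$ by its real part.
\end{proof}

\section{The cubic coefficient of a resonant mode}\label{sec5}

Fix an admissible wave $(\eta_0,\omega_0)$ and a number $s\ge s_0$. Let $n$ be a large integer, and put
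\[
N=n^2,\qquad\alpha=N^{-s},\qquad |u|_r=\norm{(1-N^{-2}(\p_x^2+\p_y^2))^{r/2}u}_0.
\]
For a function $u$, the notation $u=O(c)$ now means that $|u|_r\le C_rc$ for every $r$. Multiplicative constants may depend on $s$ and on $(\eta_0,\omega_0)$, but not on $n$. \emph{Exponents denoted by $C$ are absolute}, and $s_0$ is taken large compared with them. Since $|u|_r$ is comparable to $\norm u_0+N^{-r}\norm u_r$, the estimates \eqref{tame} and \eqref{hyper} hold in the norms $|\cdot|_r$ with an extra factor $N^C$. A term is \emph{negligible} if it is $O(N^{-M})$, where $M$ can be made as large as we wish by carrying the truncated expansions further. In the end we take $M=10s$.

By Proposition \ref{linear}(a), $A$ is an automorphism of $C_e^\infty$ at $(\eta_0,\omega_0)$. So the equation $\F(\eta,\omega)=0$ has a formal power series solution in $\omega-\omega_0$ starting at $\eta_0$. Let $\bar\eta=\bar\eta(\omega)$ be a truncation of high order. We assume that
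\begin{equation}\label{window}
|\omega-\omega_0|\le2n^{-1/8}.
\end{equation}
Then $\bar\eta\to\eta_0$ in $C^\infty$, and $\F(\bar\eta,\omega)$ is negligible. Put $\bar p=p(\bar\eta,\omega)$. In this section all coefficients and operators refer to $(\bar\eta,\bar p)$, and we omit $\omega$ from $\F$.

Suppose that $k=(n,m)$ has $\rho$ bounded, and that the number $\delta$ of Lemma \ref{WKB}(b) satisfies
\begin{equation}\label{detune}
\alpha^2N^3\le\delta\le2\alpha^2N^3 .
\end{equation}
With $b$ from that lemma, define
\[
W=-\mu\tau^{1/2}n^{-1}\Pi(-ie_kb),\qquad w=UW,\qquad\phi=-a^{-1}\D w .
\]
At the flat state $\phi$ is $\cos nx\cos my$ to leading order. In general $\norm\phi_0$ and $N\norm W_0^2$ are comparable to $1$. By \eqref{lin} and \eqref{defL},
\begin{equation}\label{quasi}
G^{-1}\dv(V\phi)=w-G^{-1}Lw,\qquad F_\eta\phi=-\D G^{-1}Lw,\qquad Lw=\delta(U^*)^{-1}W,
\end{equation}
the last identity holding up to a negligible term.

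\begin{proposition}\label{twist}
If $\eps_0$ is small enough, independently of $(\eta_0,\omega_0)$, then the following holds for large $n$. First,
\begin{equation}\label{almost}
A\phi=O(\alpha^2N^C),\qquad\av{Av,\phi}=O(\alpha^2N^C)\norm v_{r_0}\quad(v\in C_e^\infty).
\end{equation}
Second, there is $h=O(N^3)$ in $C_e^\infty$ such that, for $t=O(\alpha)$, the function $\eta_t=\bar\eta+t\phi+t^2h$ satisfies
\begin{gather}
\F(\eta_t)=O(\alpha^3N^C),\qquad\p_t\F(\eta_t)=O(\alpha^2N^C),\label{resid}\\
\av{\F(\eta_t),\phi}=T_1t+T_3t^3+O(\alpha^4N^C),\qquad
\p_t\av{\F(\eta_t),\phi}=T_1+3T_3t^2+O(\alpha^3N^C).\label{bif}
\end{gather}
Here $T_1$ is comparable to $\alpha^2N^2$, and $-T_3$ is comparable to $N^2$.
\end{proposition}

\begin{proof}
\step1 We set up a calculus of oscillating functions. Say that $u$ has \emph{order} $\sigma$ if, up to a negligible term, it is a finite sum
\[
N^\sigma\sum c_{jl}\,e^{i(jnX+lmY)}
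\]
with the $c_{jl}$ bounded in $C^\infty$. The term with index $(j,l)$ is the \emph{harmonic} $(j,l)$. Thus $\phi$ has order $0$ and harmonics $(\pm1,\pm1)$. Orders add under multiplication. The mean of any harmonic other than $(0,0)$ is negligible.

The operators $\D,\nabla,G,G^{-1}$ preserve each harmonic. The operator $\D=(\D X)\p_X$ raises the order by at most $\frac12$. The operators $\nabla$ and $G$ raise it by at most $1$ if $l\ne0$, by at most $\frac12$ if $l=0\neq j$, and not at all if $j=l=0$. By Lemma \ref{symbol}, $G$ acts on a harmonic other than $(0,0)$, to leading order, as multiplication by $\lambda(jn\nabla X+lm\nabla Y)$. It can therefore be inverted term by term, and $G^{-1}$ lowers the order by the same amounts. In particular $G^{-1}\dv$ never raises the order.

In every expression below, $c_{jl}$ is the sum of a \emph{leading coefficient} and a term $O(N^{-1/2})$. The leading coefficient is found by replacing $b$ with $b_0$ and $m/N$ with $\nu$, and keeping the leading term in each of the rules above. It is thus obtained from $(\bar\eta,\bar p)$ by a fixed finite number of tame operations. Consequently it differs from its value at $(0,\bar p)$ by at most a constant times $\eps_0$, and \emph{this constant does not depend on $(\eta_0,\omega_0)$}.

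\step2 In Steps 2 and 3 a subscript $j$ denotes the coefficient of $t^j$ along $\eta=\bar\eta+t\phi$, with $p=\bar p$ fixed. We claim that
\begin{equation}\label{orders}
V_j,\ B_j\text{ have order }j-\tfrac12,\qquad F_j\text{ has order }j-1\qquad(j=1,2,3).
\end{equation}
Extend the potential $\bar\Phi$ of $\bar\eta$ smoothly across the surface. Its Laplacian vanishes to infinite order there. So, as far as Taylor coefficients in $t$ are concerned, $\Phi-\bar\Phi$ is harmonic, and its trace $\tilde w=\sum t^jw_j$ satisfies
\begin{equation}\label{flux}
G(\eta)\tilde w=\dv\int_{\bar\eta}^{\eta}\nabla\bar\Phi\,dz .
\end{equation}
Hence $w_1=G^{-1}\dv(V\phi)$ has order $-\frac12$. The Taylor coefficients of the integral in \eqref{flux} have order $0$.

Differentiating \eqref{shape} repeatedly shows that $G_j$ is a sum of compositions containing $j$ factors $\phi$, smooth multipliers, and $j+1$ operators $G$ or $\nabla$. The leftmost operator is $G$ or $\dv$. So $G^{-1}G_j$ raises the order by at most $j$. By \eqref{flux} and induction, $w_j$ has order $j-\frac32$.

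The surface values of $\nabla_3(\Phi-\bar\Phi)$ are $V_{\tilde w}$ and $B_{\tilde w}$, computed from \eqref{shape} at $\eta$. Their coefficients of $t^j$ have order $j-\frac12$, which gives the first half of \eqref{orders}. The only term of $F$ that could have order above $j-1$ is the scalar product of these values with the unperturbed velocity $(V,B)$. Since $B=V\cdot\nabla\bar\eta$, this product equals $\D\tilde w-tB_{\tilde w}\D\phi$, whose coefficient of $t^j$ has order $j-1$. This proves \eqref{orders}. It also follows that $a_1$ has order $1$ and $a_2$ has order $2$.

\step3 We next expand $\nu$ and $\kappa$. Taking Taylor coefficients in \eqref{eik} gives
\begin{equation}\label{lineik}
\p_XY_j=R_j,\qquad2\p_XX_j-(\p_Y+\beta\p_X)Y_j-\nu_j/\nu=R_j',
\end{equation}
where $R_j,R_j'$ involve $V_j$, $a_j$, $\nabla\phi$ and the coefficients of lower index. This system is solved by integrating in $X$ and $Y$, the constants being fixed by parity. In particular $\nu_j$ is the mean of $-\nu(R_j'+\beta R_j)$ with respect to $dX\,dY$.

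The functions $R_1$ and $R_1'$ have orders $\frac12$ and $1$, and harmonics $(\pm1,\pm1)$. So $\nu_1$ is negligible, $Y_1$ has order $0$, and $X_1$ has order $\frac12$. Then $R_2$ and $R_2'$ have orders $\frac32$ and $2$. Therefore
\begin{equation}\label{nu2}
\nu_2=O(N^2).
\end{equation}
We have $J_1=J(\p_XX_1+\p_YY_1)$ and $\nabla^2\phi(V,V)=\D^2\phi-\D V\cdot\nabla\phi$. So by \eqref{coef}, the first variations of $J,\Theta,\log\psi,\lambda_0$ have order $1$, and $\beta_1,q_1$ have order $\frac32$. All of them have harmonics $(\pm1,\pm1)$, so $\kappa_1$ is negligible.

The coefficient of $t^2$ in the integrand of \eqref{kappa} contains two kinds of terms. Those of the first kind are linear in $X_2,Y_2,\nu_2,V_2,B_2$ and their derivatives. After integrating by parts and using \eqref{lineik}, their means are means of $R_2,R_2',V_2,B_2$ against functions bounded in $C^\infty$. They contribute $O(N^2)$.

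Terms of the second kind are products of two first variations. Such products have order $2$ in $J_2$, $\Theta_2$, $(\log\psi)_2$ and the second variation of $\lambda_0$. They have order $\frac52$ in $\beta_2$, which is linear in $\nabla X$, and in $q_2$, since $q=\D\log\psi/\D X$. The only remaining products of order above $\frac52$ are $\beta_1^2$ and $q_1^2$. Hence
\begin{equation}\label{kappa2}
\kappa_2=\Big\langle\Big(\frac{\beta_1^2}{4\nu}-\nu q_1^2\Big)J\Big\rangle+O(N^{5/2})=O(N^3).
\end{equation}

The same integration by parts shows that the functionals $\omega_\eta$ and $p_\eta$ are given by densities bounded in $C^\infty$. So they are negligible on every harmonic other than $(0,0)$. Since $F_p$ is bounded in $C^\infty$, the term $\av{F_p,\phi}$ is negligible too. Now \eqref{almost} follows from \eqref{detune}, \eqref{quasi} and the symmetry of $F_\eta$. By \eqref{quasi} again,
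\[
T_1:=\av{A\phi,\phi}=\delta\norm W_0^2+O(\alpha^4N^C),
\]
which is comparable to $\alpha^2N^2$.

\step4 We construct $h$. By Step 3, the coefficients of $t$ and $t^2$ in $p(\bar\eta+t\phi,\omega)$ are respectively negligible and $O(N^3)$. So, up to a negligible term, the coefficient of $t^2$ in $\F(\bar\eta+t\phi)$ is $F_2^{\rm osc}+f^0$. Here $F_2^{\rm osc}$ consists of the harmonics $(0,\pm2)$, $(\pm2,\pm2)$, $(\pm2,0)$ of $F_2$, and $N^{-3}f^0$ is bounded in $C^\infty$.

By \eqref{lin} and \eqref{eik}, $F_\eta$ acts on the harmonic $(j,l)$, to leading order, as multiplication by
\[
a(1-j^2/|l|)\quad\text{if }l\ne0,\qquad\qquad -|j|n(\D X)^2/\lambda(\nabla X)\quad\text{if }l=0\neq j .
\]
On the three types of harmonic in $F_2^{\rm osc}$ these factors are $a$, $-a$, and a nonvanishing function of order $\frac12$. So we can solve $F_\eta h^{\rm osc}=-F_2^{\rm osc}$ term by term, up to a negligible error. The function $h^{\rm osc}$ has order $1$, and its harmonics $(\pm2,0)$ have order $\frac12$.

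By \eqref{window}, $A$ differs from its value at $(\eta_0,\omega_0)$ by $n^{-1/8}$ times a bounded family of operators on $C^\infty$. A finite Neumann series therefore gives $h^0$, with $N^{-3}h^0$ bounded in $C^\infty$, such that $Ah^0+f^0$ is negligible.

Put $h=h^{\rm osc}+h^0$. Then the coefficient of $t^2$ in $\F(\eta_t)$ is negligible. Taylor's formula and \eqref{tame} give \eqref{resid} and \eqref{bif}, where $T_3$ is the coefficient of $t^3$ in $\av{\F(\eta_t),\phi}$.

\step5 We find a formula for $T_3$. Let $p_2=O(N^3)$ be the coefficient of $t^2$ in $p(\eta_t,\omega)$, and put $v=(h^0,p_2)$. Write $\p_v$ for the derivative at $(\bar\eta,\bar p)$ in the direction $v$. The invariants are constant along $(\eta_t,p(\eta_t,\omega))$. Hence, up to negligible terms,
\begin{equation}\label{counter}
\p_v\nu=-\nu_2,\qquad\p_v\kappa=-\kappa_2 .
\end{equation}
Since $F$ is a gradient and $\av{F_p,\phi}$ is negligible, we also have, up to a negligible term,
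\[
T_3=\av{F_3,\phi}+2\av{F_2,h^{\rm osc}}+\av{(\p_vF_\eta)\phi,\phi}.
\]

To evaluate the last term, replace $(\bar\eta,\bar p)$ by $(\bar\eta,\bar p)+t'N^{-3}v$ with $|t'|\le N^{-1}$, keeping $k$ fixed. Then $\rho$ stays bounded, so \eqref{quasi} remains valid. Its error is negligible on this interval, and the second derivative of the error in $t'$ is $O(N^C)$. By interpolation the first derivative of the error is negligible too. We may thus differentiate the identity $F_\eta\phi=-\delta\,\D G^{-1}(U^*)^{-1}W$ and pair the result with $\phi$. Using \eqref{quasi} and the symmetry of $F_\eta$, we get
\[
\av{(\p_vF_\eta)\phi,\phi}=\norm W_0^2\,\p_v\delta+O(\alpha^2N^C).
\]
Now $\delta=m-\nu N+\kappa+N^{-1}\delta'$, where $\delta'$ is a function of $(\eta,p,\rho)$ with bounded derivatives. Also $\p_v\rho=N\nu_2=O(N^3)$ by \eqref{nu2} and \eqref{counter}. Therefore $\p_v\delta=N\nu_2-\kappa_2+O(N^2)$, and
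\begin{equation}\label{T3}
T_3=\av{F_3,\phi}+2\av{F_2,h^{\rm osc}}+\norm W_0^2(N\nu_2-\kappa_2)+O(N).
\end{equation}
The inverse of $A$ at $(\eta_0,\omega_0)$, which may be very large, thus enters only the error term. By \eqref{orders}, \eqref{nu2} and \eqref{kappa2}, each of the three main terms is $N^2$ times a leading coefficient, up to $O(N^{3/2})$. By Step 1 it is enough to compute these coefficients at $\bar\eta=0$.

\step6 Let $\bar\eta=0$. All formulas in this step are understood to leading order. Put $K=\tau m$. By \eqref{flat} we have $n^2=\mu K$, and
\[
\phi=\cos nx\cos my,\qquad w_1=-\frac nK\sin nx\cos my .
\]
From \eqref{shape},
\[
G_1=-G\phi G-\dv\phi\nabla,\qquad G_2=\tfrac12(\Delta\phi^2G+G\phi^2\Delta)+G\phi G\phi G .
\]
Expanding \eqref{energy}, we find
\[
E_4=\tfrac12\av{w_1,G_2w_1}-\tfrac12\av{G_1w_1,G^{-1}G_1w_1},\qquad
F_2=\tfrac12\big(|\nabla w_1|^2-(Gw_1)^2\big)-\p_xG^{-1}G_1w_1 .
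\]
In the harmonics $(\pm2,\pm2)$ the two terms of $G_1w_1$ are $\pm nK\sin nx\cos nx\cos2my$, and they cancel. The remaining harmonics of $G_1w_1$ are $(\pm2,0)$, of order $1$. So the second term of $E_4$ is $O(N^{3/2})$. For the first term,
\[
\av{w_1,G_2w_1}=-Kn^2\av{\sin^2nx\cos^2nx}\big(\av{\cos^4my}-\tfrac12\av{\cos^22my}\big)=-\frac{\mu K^2}{64}.
\]
Hence $\av{F_3,\phi}=4E_4=-\mu K^2/32$.

The harmonics with $l\ne0$ of $F_2$ and of $h^{\rm osc}$ are respectively
\[
-\frac{n^2}4(1-\cos2nx)\cos2my,\qquad\frac K4(1+\cos2nx)\cos2my .
\]
Those with $l=0$ contribute only $O(N^{3/2})$ to $\av{F_2,h^{\rm osc}}$. So $2\av{F_2,h^{\rm osc}}=-\mu K^2/32$.

Finally, $V_1=(0,n\sin nx\sin my)$ and $B_1=-n\sin nx\cos my$. From $a=\mu+\D B$ and $\D Y=0$ we obtain
\[
a_1=-\mu K\phi,\qquad\av{a_2}=\av{V_1\cdot\nabla B_1}=\frac{\mu K^2}4,\qquad\p_yY_1=K\phi .
\]
The second equation in \eqref{eik} gives $2\p_xX_1=a_1/\mu+\p_yY_1=0$. So the leading coefficient of $X_1$ vanishes, and with it those of $\beta_1=\p_yX_1$ and $q_1=\frac12\p_x^2X_1$. By \eqref{kappa2}, $\kappa_2$ vanishes at order $N^3$. Taking the mean of the coefficient of $t^2$ in the same equation gives
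\[
\nu_2/\nu=-\mu^{-1}\av{a_2+a_1\p_yY_1}=-\tfrac14K^2+\tfrac14K^2=0
\]
at order $N^2$. Thus the third term of \eqref{T3} has zero leading coefficient at the flat state.

The three terms add up to $-\mu K^2/16=-N^2/(16\mu)$. Returning to general $\bar\eta$, we conclude that
\[
T_3=-N^2\Big(\frac1{16\mu}+O(\eps_0)+O(N^{-1/2})\Big),
\]
where the constant in $O(\eps_0)$ is independent of $(\eta_0,\omega_0)$. This completes the proof.
\end{proof}

\begin{remark}
At the flat state, the equation $T_1+T_3t^2=0$ reads $n^2=\mu K(1-t^2K^2/4)$ to leading order. This is the classical relation between the frequency $n$ and the amplitude $t$ of a standing wave of wave number $K$ on deep water \cite{PP}.
\end{remark}

\section{Bifurcation at a high resonance}\label{sec6}

We keep the notation of Section \ref{sec5} and prove Proposition \ref{key}. We use the following form of the Nash--Moser theorem, whose proof closes the section. The norms $|\cdot|_r$ are extended in the obvious way to pairs in $C_e^\infty\times\mathbb R$.

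\begin{lemma}\label{NM}
Let $D\geq1$ be an integer, let $\mathsf b=8D+8$, and let $u_0\in C_e^\infty\times\mathbb R$ satisfy $|u_0|_r\le C_r$ for all $r$. Let $\mathcal G$ be a $C^2$ map into $C_e^\infty\times\mathbb R$, defined on the smooth $u$ with $|u-u_0|_{2D}\le\Gamma^{-1}$. Suppose that $\mathcal G'(u)$ is invertible and that, for all $r\ge0$,
\begin{align*}
|\mathcal G(u)|_r&\le C_r\Gamma(1+|u|_{r+D}),&
|\mathcal G'(u)^{-1}f|_r&\le C_r\Gamma(|f|_{r+D}+|u|_{r+D}|f|_D),\\
|\mathcal G'(u)v|_D&\le\Gamma|v|_{2D},&|\mathcal G''(u)[v,v]|_D&\le\Gamma|v|_{2D}^2 .
\end{align*}
Suppose also that $\Gamma$ is large enough in terms of $D$ and the $C_r$, and that $|\mathcal G(u_0)|_D\le\epsilon\le\Gamma^{-\mathsf b}$. Then $\mathcal G$ has a smooth zero $u$ with $|u-u_0|_r\le C_r'\epsilon^{7/8}$ for all $r$, where $C'_r$ depends only on $D$ and the given constants. If $\mathcal G$ and $u_0$ depend continuously on a parameter, with the same constants, then so does $u$.
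\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
\step1 We choose $\omega$. Let $\omega_0=(\nu_0,\kappa_0)$ be a density point of $\mathrm{DC}(\gamma)$, and put $\ell=n^{-1/8}$. For large $n$ there is $\nu_*$ with $|\nu_*-\nu_0|\le\ell$ such that the set
\[
\mathcal E=\{\kappa:\ |\kappa-\kappa_0|\le\ell,\ (\nu_*,\kappa)\in\mathrm{DC}(\gamma)\}
\]
has measure at least $\ell$. Let $m$ be an integer nearest to $\nu_*n^2$, and let $k=(n,m)$.

Consider $\delta$ as a function of $\omega$, for $\nu-\nu_*=O(n^{-2})$ and $|\kappa-\kappa_0|\le\ell$. By Lemma \ref{WKB}(b),
\[
\delta=m-\nu n^2+\kappa+O(n^{-2}),\qquad\p_\nu\delta=-n^2+O(1),\qquad\p_\kappa\delta=1+O(n^{-2}).
\]
So for each value of $\delta$ in the interval \eqref{detune} we can solve for $\nu=\nu(\kappa,\delta)$, and
\[
\nu-\nu_*=O(n^{-2}),\qquad\p_\kappa\nu=n^{-2}(1+O(n^{-2})).
\]
We look for $\kappa\in\mathcal E$ such that \eqref{DC} holds with $\gamma/2$ at every $k'=(n',m')\ne k$.

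If $n'\le n^{1/2}$, then replacing $\nu_*$ by $\nu$ changes $\Lambda(k')$ by $O(n^{-1})$, which is less than $\frac\gamma2n'^{-3/2}$. If $n'=n$ and $m'\ne m$, then $|\Lambda(k')|\ge\frac12$. For the remaining $n'$, the function $\kappa\mapsto\nu n'^2-\kappa$ is monotone, with derivative comparable in modulus to $|n'^2-n^2|/n^2$. Hence the set of $\kappa$ to be excluded has measure at most a constant times
\[
\sum_{n'>n^{1/2},\ n'\ne n}n'^{-3/2}\Big(\ell+\frac{n^2}{|n'^2-n^2|}\Big)=O(n^{-1/4})=o(\ell).
\]
So for each $\delta$ a set of $\kappa$ of positive measure remains. The map $(\kappa,\delta)\mapsto\omega$ is a diffeomorphism, so the resulting $\omega$ fill a set of positive planar measure. We choose a Diophantine one among them. Then \eqref{window} and \eqref{detune} hold, and both parts of Proposition \ref{linear} apply, with $k_*=k$.

\step2 We invert a bordered operator. Let $\eta\in C_e^\infty$ satisfy $\norm{\eta-\bar\eta}_{2r_1}\le N^{-C_1}$, where $C_1$ is a large absolute constant. By \eqref{almost} and \eqref{tame},
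\begin{equation}\label{almost2}
\norm{A(\eta)\phi}_{r_1}\le\epsilon',\qquad|\av{A(\eta)v,\phi}|\le\epsilon'\norm v_{r_0},\qquad\epsilon'=O(N^C)\big(\alpha^2+\norm{\eta-\bar\eta}_{2r_1}\big).
\end{equation}
Consider the system
\begin{equation}\label{border}
A(\eta)v-\zeta\phi=f,\qquad\av{v,\phi}=c
\end{equation}
for $(v,\zeta)\in C_e^\infty\times\mathbb R$. We have $\pi(\phi)\ne0$, since otherwise \eqref{hyper} and \eqref{almost2} would make $\norm\phi_0$ small. So we can write $v=v'+\vartheta\phi$ with $\pi(v')=0$. Pairing the first equation with $\phi$, using the second equation, and applying \eqref{hyper} to $v'$, we get
\[
|\zeta|\lesssim\norm f_0+\epsilon'\norm v_{r_0},\qquad
|\vartheta|\lesssim|c|+\norm{v'}_0,\qquad
\norm{v'}_{r_0}\lesssim\norm f_{2r_1}+N^{2r_1}|\zeta|+\norm{A(\eta)\phi}_{2r_1-r_0}|\vartheta| .
\]
The argument for \eqref{almost2} also bounds $\norm{A(\eta)\phi}_{2r_1-r_0}$ by $\epsilon'$. For large $C_1$ and $s_0$ the terms containing $\epsilon'$ can be absorbed. Hence
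\[
|\zeta|+|\vartheta|+\norm{v'}_{r_0}\lesssim N^C(\norm f_{2r_1}+|c|).
\]
Now apply \eqref{hyper} for general $r$ to the equation $A(\eta)v'=f+\zeta\phi-\vartheta A(\eta)\phi$. With $D=2r_1$ we obtain
\begin{equation}\label{inverse}
|(v,\zeta)|_r\le C_rN^C\big(|(f,c)|_{r+D}+|\eta|_{r+D}|(f,c)|_D\big).
\end{equation}
The operator in \eqref{border} has index zero by Proposition \ref{linear}(a). It is injective by \eqref{inverse}, and hence invertible.

\step3 We solve the equation up to a multiple of $\phi$. For $t=O(\alpha)$ apply Lemma \ref{NM} to
\[
\mathcal G(\eta,\zeta)=\big(\F(\eta)-\zeta\phi,\ \av{\eta-\eta_t,\phi}\big),\qquad u_0=(\eta_t,0).
\]
By \eqref{tame} and Step 2 we can take $\Gamma=N^C$, and by \eqref{resid} we can take $\epsilon=\alpha^3N^C$. The hypotheses hold if $s_0$ is large. We obtain smooth $\eta(t)$ and numbers $\zeta(t)$, continuous in $t$, with
\begin{equation}\label{sol}
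\F(\eta(t))=\zeta(t)\phi,\qquad\eta(t)-\eta_t=O(\alpha^{5/2}N^C).
\end{equation}
Pair the equation with $\phi$ and expand about $\eta_t$. By \eqref{almost2} the linear term is $O(\alpha^{7/2}N^C)$. So \eqref{bif} gives
\[
\zeta(t)\norm\phi_0^2=T_1t+T_3t^3+O(\alpha^{7/2}N^C).
\]
Recall that $T_1$ is comparable to $\alpha^2N^2$ and $-T_3$ to $N^2$. Hence $\zeta(t)>0$ when $t$ is a small fixed multiple of $\alpha$, and $\zeta(t)<0$ when $t$ is a large fixed multiple of $\alpha$. We fix $t$ in between with $\zeta(t)=0$, and put $\eta=\eta(t)$. Then $\F(\eta,\omega)=0$ and
\begin{equation}\label{root}
T_1+T_3t^2=O(\alpha^{5/2}N^C).
\end{equation}

\step4 We show that $A(\eta)$ is injective. Suppose that $A(\eta)v=0$ with $v\ne0$. By \eqref{inverse} we have $\av{v,\phi}\ne0$. So we may normalize $v$ by $\av{v-\p_t\eta_t,\phi}=0$. By \eqref{resid} and \eqref{sol},
\[
A(\eta)\p_t\eta_t=\p_t\F(\eta_t)+O(\alpha^{5/2}N^C)=O(\alpha^2N^C).
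\]
Then \eqref{inverse} gives $v-\p_t\eta_t=O(\alpha^2N^C)$. Using \eqref{almost2}, \eqref{bif} and \eqref{root}, we find
\[
0=\av{A(\eta)v,\phi}=T_1+3T_3t^2+O(\alpha^{5/2}N^C)=2T_3t^2+O(\alpha^{5/2}N^C).
\]
This is impossible for large $n$, because $-T_3t^2$ is comparable to $\alpha^2N^2$.

\step5 It remains to estimate the norms. By \eqref{sol},
\[
\eta=\bar\eta+t\phi+O(\alpha^2N^C),
\]
with $t$ comparable to $\alpha=N^{-s}$. For $r<s$ we therefore have
\[
\norm{\eta-\bar\eta}_{C^r}\lesssim N^{r-s}+N^{r+2+C-2s}\to0,
\]
while $\bar\eta\to\eta_0$ in $C^\infty$. In particular $\norm\eta_{r_0}<\eps_0$ for large $n$, so $(\eta,\omega)$ is admissible.

Let $\chi\ge0$ be a nonzero smooth function supported in $\mathsf B$. By Step 1 of Section \ref{sec5}, the coefficients of the four harmonics of $\phi$ are uniformly close to $\frac14$. Hence $|\av{\eta\chi e_{-k}}|\gtrsim\alpha$. On the other hand, the decay of Fourier coefficients in the variables $(X,Y)$ gives $|\av{\eta\chi e_{-k}}|\lesssim N^{-r}\norm\eta_{C^r(\mathsf B)}$. So
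\[
\norm\eta_{C^r(\mathsf B)}\gtrsim N^{r-s}.
\]
On the line $y=0$ we have $Y=0$, and $\phi$ has two harmonics $e^{\pm inX}$ with coefficients close to $\frac12$. The same argument in one variable gives $\norm{\eta(\cdot,0)}_{C^r(\mathsf I)}\gtrsim n^{r-2s}$. Letting $n\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{NM}]
Put $\vartheta_0=\epsilon^{-1/\mathsf b}\ge\Gamma$ and $\vartheta_{j+1}=\vartheta_j^{3/2}$. Let $\Pi_j$ be the Fourier projection onto the frequencies $\xi$ with $1+N^{-2}|\xi|^2\le\vartheta_j^2$, acting as the identity on the factor $\mathbb R$. Define
\[
u_{j+1}=u_j-\Pi_jg_j,\qquad g_j=\mathcal G'(u_j)^{-1}\mathcal G(u_j).
\]
We show by induction that $|\mathcal G(u_j)|_D\le\vartheta_j^{-\mathsf b}$. This bound gives $|g_j|_0\lesssim\vartheta_j^{1-\mathsf b}$ and $|\Pi_jg_j|_{2D}\lesssim\vartheta_j^{2D+1-\mathsf b}$. So the iterates stay in the ball.

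For any $r$, put $Q_j=1+|u_j|_{r+2D}$. Then $|g_j|_r\le C_r\vartheta_j^2Q_j$ and $Q_{j+1}\le C_r\vartheta_j^{2D+2}Q_j$. Since $\vartheta_0\cdots\vartheta_{j-1}\le\vartheta_j^2$, it follows that
\begin{equation}\label{gj}
|g_j|_r\le C_r'\vartheta_j^{4D+7}\qquad\text{for every }r .
\end{equation}
Taylor's formula now gives
\[
|\mathcal G(u_{j+1})|_D\le\Gamma|(1-\Pi_j)g_j|_{2D}+\Gamma|\Pi_jg_j|_{2D}^2\lesssim\vartheta_j^{6D+8-r}+\vartheta_j^{4D+3-2\mathsf b}.
\]
For $r=6D+9+2\mathsf b$ the right side is at most a constant times $\vartheta_{j+1}^{-\mathsf b}/\vartheta_j$. This closes the induction when $\Gamma$ is large.

Interpolating between the bound on $|g_j|_0$ and \eqref{gj} gives $|g_j|_r\le C_r'\vartheta_j^{2-\mathsf b}$ for every $r$. So $u_j$ converges in $C^\infty$ to a zero $u$ of $\mathcal G$, and
\[
|u-u_0|_r\le C_r'\epsilon^{1-2/\mathsf b}\le C_r'\epsilon^{7/8}.
\]
Each iterate depends continuously on any parameter, and the convergence is uniform. This proves the last assertion.
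\end{proof}

\end{document}
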